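# Almost sure dynamo action in a sheared non-helical flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a mirror-symmetric random flow, superposed on an arbitrarily weak linear shear, amplifies magnetic fields exponentially in almost every realization. This is the shear dynamo observed numerically by Yousef et al. We treat the full induction equation, and the flow may solve the randomly forced Navier–Stokes equations. The exact long-wave asymptotics of the Lyapunov exponent is obtained at every magnetic Reynolds number for flows independent of one coordinate, and at small magnetic Reynolds number for three-dimensional periodic flows. For weak flows, the maximal growth rate is of the order of the shear rate. We also show that the isotropic Kazantsev model in a tall shearing box has growing mean energy at every magnetic Reynolds number.

*Key words.* Induction equation, Lyapunov exponent, shear dynamo, incoherent α-effect, random dynamical system

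*Mathematics Subject Classification (2020).* 37H15, 76W05, 76E25, 60H15.

## 1 Introduction

This paper concerns the induction equation in a linear shear flow,

$$
D_tB=SNB+\nabla\times(u\times B)+\eta\Delta B,\qquad \nabla\cdot B=0,\tag{1.1}
$$

where $D_t=\partial_t+Sx_1\partial_2$, $NB=B_1e_2$, and $\eta>0$ is the resistivity. The fluid velocity is $Sx_1e_2+u$. The shear alone produces at most linear growth of $B$. If $u$ is random with a mirror-symmetric law, then it has neither mean helicity nor a mean α-effect. The *shear dynamo problem* asks whether the two together nevertheless generate magnetic field, and at what rate.

We use the standard shearing box. For a wave vector $p$, put $p(t)=(p_1-Stp_2,p_2,p_3)$. Let $\mathcal P$ be $\mathbb Z^3$ or $\mathbb Z^2\times\{0\}$. We call $F=\sum_{p\in\mathcal P}F_p(t)e^{ip(t)\cdot x}$ *shear-periodic*, and write $\langle F\rangle=F_0$ and $\|F\|^2=\sum|F_p|^2$. The random input is

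$$
f(t,x)=\sum_{p\in\mathcal P\setminus\{0\}}g(|p(t)|)\,\Pi_{p(t)}\big(\xi_{n,p}\cos (p(t)\cdot x)+\xi'_{n,p}\sin (p(t)\cdot x)\big),\qquad n-1<t\le n.\tag{1.2}
$$

Here $\Pi_p$ is the orthogonal projection onto $p^\perp$, and the $\xi_{n,p},\xi'_{n,p}$ are independent and uniform in the unit ball of $\mathbb R^3$. The function $g\ge0$ is continuous, compactly supported and positive on $[1,3]$. We take $1/S\in\mathbb N$, so that the renewal time divides the time period of the box.

The velocity is either the renewing flow $u=\varepsilon f$, or the unique small mean-zero solution, defined for all $t\in\mathbb R$, of the Navier–Stokes equations

$$
D_tu+SNu+u\cdot\nabla u+\nabla P=\nu\Delta u+\varepsilon f,\qquad\nabla\cdot u=0.\tag{1.3}
$$

For (1.3) we always require $0<\varepsilon\le\varepsilon_0(\nu,g)$. We treat two cases.

* **(a)** $\mathcal P=\mathbb Z^2\times\{0\}$, and the magnetic Reynolds number $\varepsilon/\eta>0$ is arbitrary. The flow has three components and does not depend on $x_3$.
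* **(b)** $\mathcal P=\mathbb Z^3$, and $\varepsilon>0$ is small in terms of $\eta,\nu,g$.

For $0<|k|\le\frac12$, let $\Phi_k(t)$ be the solution operator of (1.1) on solenoidal fields $e^{ikx_3}F$ with $F$ shear-periodic. If $kL\in\mathbb Z$ for an integer $L$, these fields fit into a box of height $2\pi L$. The *dynamo exponent*

$$
\lambda(k)=\lim_{t\to\infty}\frac1t\log\|\Phi_k(t)\|
$$

exists almost surely and is deterministic. Our main result shows that it is positive for all long waves.

**Theorem 1.1.** *Assume (a) or (b). There are numbers $a=a(S)$, bounded above and away from zero uniformly in $S$, with the following property. For every $\theta>0$ there is $\kappa>0$, independent of $S$, such that*

$$
\left|\frac{\lambda(k)}{(aS|k|)^{2/3}}-c_*\right|\le\theta\quad\text{if }0<k^2\le\kappa S,\qquad c_*=\Big(\frac32\Big)^{1/3}\frac{\Gamma(2/3)}{\Gamma(1/3)}\approx0.579 .
$$

*For each seed $b\,e^{ikx_3}$ with $0\ne b\perp e_3$, the upper and lower exponential growth rates of the mean field almost surely obey the same bounds.*

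The number $a^2$ is the asymptotic variance of one component of the electromotive force, see (2.7). For weak flows we can also control all other wave numbers.

**Theorem 1.2.** *Let $\varepsilon>0$ be small in terms of $\eta,\nu,g$. There are $c,C>0$, independent of $S$, such that*

$$
\lambda(k)\le CS-\tfrac14\eta k^2\qquad\text{and}\qquad cS\le\sup_k\lambda(k)\le CS .
$$

*Every $k$ with $\lambda(k)\ge\frac12\sup\lambda$ satisfies $c\sqrt S\le|k|\le C\sqrt S$.*

In these two theorems the flow repeats itself along the height of the box. Our third result concerns a flow that does not. Take $\mathcal P=\mathbb Z^2\times L^{-1}\mathbb Z$ with $L\in\mathbb N$, replace the coefficients in (1.2) by independent standard white noises, put $u=\varepsilon L^{-1/2}f$, and read (1.1) in the Stratonovich sense. This is the isotropic non-helical Kazantsev model [5], with intensity of order $\varepsilon^2$ for all $L$.

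**Theorem 1.3.** *For all $\varepsilon,\eta>0$ there are $c,C>0$ with the following property. If $S\in(0,1]$ and $L\ge CS^{-2/3}$, then some solution of the Kazantsev model with a seed $e_2\cos kx_3$ satisfies*

$$
\liminf_{t\to\infty}\frac1t\log\mathbb E\|B(t)\|^2\ge cS^{4/3}.
$$

Vishniac and Brandenburg [17] proposed that shear can cooperate with an α-effect that fluctuates about zero. Yousef et al. [18] found dynamo action in simulations of non-helically forced tall shearing boxes, with growth rate proportional to $S$ and wave number proportional to $\sqrt S$. The explanation has been disputed. The shear–current effect [14] and Proctor's model [11] predict rates of order $S^2$, and the closures in [6] give no mean-field growth from homogeneous helicity fluctuations. See [12] for a review.

The closest earlier work is that of Heinemann, McWilliams and Schekochihin [3], extended in [8]. For $x_3$-independent shearing waves at small Reynolds numbers, they combined the quasilinear approximation with a truncated cumulant expansion. They obtained the root-mean-square growth rate $4^{-1/3}(aS|k|)^{2/3}-\eta k^2$, which explains the observed scalings. Mitra and Brandenburg [9] reached the same conclusion for a mean-field model with a prescribed white-noise α.

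We know of no earlier proof of the effect for equation (1.1) itself. Theorems 1.1 and 1.2 use no closure and concern individual realizations. Growth of moments does not imply such a statement, and indeed $c_*<4^{-1/3}\approx0.630$. The rigorous dynamos in [1, 13] rely on a nonzero mean α-effect, while the random fast dynamo of [15] is a specially constructed flow at small resistivity.

Two points need particular care. The mean field has to be separated from the small scales with errors that remain negligible for infinite time. The variance $a^2$ has to be bounded below uniformly in $S$, including where no expansion in the magnetic Reynolds number is available. We use the Bloch decomposition of Roberts [13], Zeldovich's antidynamo argument [19], Gordin's martingale decomposition [2] and perturbed test functions [7]. The power $2/3$ comes from the rescaling of noisy nilpotent systems in [10], of which [16] has a version for correlated noise. The Airy function calculation that gives $c_*$ is taken from Horvai [4].

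Section 2 prepares the analysis of $\lambda(k)$. Subsection 2.1 treats the velocity, Subsection 2.2 reduces (1.1) to an equation in $\mathbb C^2$, Subsection 2.3 studies its random coefficient, and Subsection 2.4 solves the limiting problem. The theorems are proved in Section 3, and Section 4 records what remains open.

## 2 Analysis of the dynamo exponent

Constants never depend on $S$, $k$, time or the realization. The constants $C,\gamma,k_0$ in the upper estimates of this section are also uniform for $\varepsilon$ in any bounded part of the permitted range.

### 2.1 The random velocity field

Note that $|p(t)|\ge1$ for $p\in\mathbb Z^3\setminus\{0\}$. Hence $\|\nabla F\|\ge\|F\|$ for mean-zero fields, and $|F|_1:=\sum|p(t)||F_p|$ controls $F$ and $\nabla F$ uniformly. Boundedly many terms of (1.2) are active during each unit time interval, so $|f|_1\le C$.

An *input* is any choice of the coefficients in the unit ball. For two inputs we set

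$$
\omega(t)=\sup_{s\le t}e^{-\gamma(t-s)}|f(s)-\tilde f(s)|_1 .
$$

**Lemma 2.1.** *For small $\gamma>0$ and all inputs,*

$$
|u(t)|_1\le C\varepsilon,\qquad |u(t)-\tilde u(t)|_1\le C\varepsilon\,\omega(t),\qquad |u-\varepsilon u^{\rm lin}|_1\le C\varepsilon^2 .
$$

*Here $u^{\rm lin}=f$ for the renewing flow. For (1.3), $u^{\rm lin}$ is the bounded solution of the linearized equation with force $f$.*

*Proof.* Only (1.3) requires an argument. After the pressure is eliminated, its linear part reads

$$
\dot u_p=-S(u_p)_1\Big(e_2-\frac{2p_2\,p(t)}{|p(t)|^2}\Big)-\nu|p(t)|^2u_p,\qquad u_p\perp p(t).\tag{2.1}
$$

The vector in brackets has length one. For $\nu=0$ the quantity $|p(t)|^2(u_p)_1$ is conserved. Since $|p(s)|\le(1+|t-s|)|p(t)|$, the propagator $V_p$ of (2.1) satisfies, with $\tau=t-s>0$,

$$
|V_p(t,s)|\le(1+\tau)^3e^{-\nu\int_s^t|p|^2},\qquad \int_s^t|p|^2\ge\max\Big\{\tau,\frac{\tau|p(t)|^2}{1+\tau}\Big\}.
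$$

Therefore $|p(t)||V_p(t,s)|\le C\tau^{-1/2}e^{-\nu\tau/4}$. We also have $\sum_p|(u\cdot\nabla v)_p|\le|u|_1|v|_1$. For small $\varepsilon$, the equation

$$
u_p(t)=\int_{-\infty}^tV_p(t,s)\Pi_{p(s)}(\varepsilon f-u\cdot\nabla u)_p(s)\,ds
$$

is thus solved by contraction in a ball $\sup_t|u|_1\le C\varepsilon$. This gives the first and third estimates.

If $\gamma\le\nu/8$, the finite quantity $d(t)=\sup_{s\le t}e^{-\gamma(t-s)}|u(s)-\tilde u(s)|_1$ satisfies $d\le C\varepsilon(\omega+d)$. This gives the second estimate. ∎

Let $\mathcal F_n$ be generated by the coefficients with time index at most $n$. By the lemma, $u(t)$ is $\mathcal F_n$-measurable for $t\le n$. The relabelling $(n,p)\mapsto(n+1/S,\,p+p_2e_1)$ defines an ergodic measure-preserving transformation, which shifts $u$ in time by $1/S$. Kingman's subadditive theorem then gives the existence of $\lambda(k)$.

### 2.2 Reduction to the mean field

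We remove the factor $e^{ikx_3}$, which replaces $\nabla$ by $\nabla_k=\nabla+ike_3$. Write $B=b+h$ with $b=\langle B\rangle$. Solenoidal fields have $b_3=0$. We keep this condition, so that $b\in\mathbb C^2$, and otherwise drop the divergence constraint.

With $QF=F-\langle F\rangle$, equation (1.1) becomes

$$
\begin{aligned}
\dot b&=(SN-\eta k^2)b+ik\,\mathcal E(t)h, & \mathcal E(t)h&=e_3\times\langle u\times h\rangle,\\
D_th&=SNh+\nabla_k\times Q(u\times h)+\eta\nabla_k^2h+R_k(t)b,\quad & R_k(t)b&=\nabla_k\times(u\times b).
\end{aligned}\tag{2.2}
$$

We have $\|\mathcal E\|+\|R_k\|\le C\varepsilon$ and $\|R_k-R_0\|\le C\varepsilon|k|$. Let $T_k(t,s)$ be the propagator of the second equation with $b=0$.

**Lemma 2.2.** *There are $\gamma,k_0>0$ such that, for $|k|\le k_0$, $s\le t$ and any two inputs,*

$$
\|T_k(t,s)\|\le Ce^{-2\gamma(t-s)},\qquad\|T_k(t,s)-\tilde T_0(t,s)\|\le C\Big(|k|+\sup_{[s,t]}|u-\tilde u|_1\Big)e^{-2\gamma(t-s)} .
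$$

*Proof.* We first prove decay for $k=0$. The argument does not depend on the initial time, which we call $0$.

In case (b), use the norm $\|h\|_K^2=K^2\|h_1\|^2+\|h_2\|^2+\|h_3\|^2$ with $K=\max\{1,1/\eta\}$. Then

$$
\frac12\frac d{dt}\|h\|_K^2\le\frac\eta2\|h\|_K^2+(CK^2\varepsilon-\eta)\|\nabla h\|_K^2,
$$

which gives exponential decay for small $\varepsilon$.

In case (a), let $h^\circ$ be the solution with $u=0$ and the same initial value. Then $\|h^\circ(t)\|\le(1+t)e^{-\eta t}\|h(0)\|$. Substitution shows that $(h_1,h_2)=(h_1^\circ+\partial_2\varphi,\;h_2^\circ-\partial_1\varphi)$, where $\varphi(0)=0$ and

$$
\begin{aligned}
(D_t+u\cdot\nabla-\eta\Delta)\varphi&=Q(u\times h^\circ)_3,\\
(D_t+u\cdot\nabla-\eta\Delta)h_3&=\partial_1(u_3h_1)+\partial_2(u_3h_2).
\end{aligned}
$$

Both scalars have mean zero, and so

$$
\frac d{dt}\|\varphi\|^2+\eta\|\nabla\varphi\|^2\le C\|h^\circ\|^2,\qquad
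\frac d{dt}\|h_3\|^2+\eta\|\nabla h_3\|^2\le C\|(h_1,h_2)\|^2 .
$$

Multiplying by $e^{\eta t/2}$ and integrating the two inequalities in turn gives $\int_0^\infty e^{\eta t/2}\|h\|^2dt\le C\|h(0)\|^2$. The basic energy inequality gives $\|h(t)\|\le C\|h(r)\|$ for $0\le t-r\le1$. Exponential decay follows.

Next let $w=h-\tilde h$ be the difference of the solutions for $(k,u)$ and $(0,\tilde u)$ with the same initial value. In the energy identity for $w$, the terms containing $\tilde h$ are bounded, after integration by parts, by

$$
C(|k|+|u-\tilde u|_1)\,\|\tilde h\|\,(\|w\|+\|\nabla_kw\|).
$$

This proves the second estimate on time intervals of bounded length.

Finally choose $t_0$ such that $\|T_0(s+t_0,s)\|\le\frac14$ for all $s$ and all inputs. Choose $k_0$ such that $\|T_k(s+t_0,s)\|\le\frac12$ for $|k|\le k_0$. Splitting $[s,t]$ into intervals of length at most $t_0$ and telescoping proves both estimates for small $\gamma$. ∎

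The response of the small scales to a uniform field is described by

$$
H_*(t)=\int_{-\infty}^tT_0(t,r)R_0(r)e^{(r-t)SN}dr,\qquad\alpha(t)=\mathcal E(t)H_*(t).\tag{2.3}
$$

Thus $\alpha(t)$ is a real $2\times2$ matrix, determined by the past of $u$. Its entry $\alpha_{12}$ is $-\alpha_{yy}$ in the notation of [3].

**Proposition 2.3.** *After decreasing $k_0$, the following holds for $0<|k|\le k_0$. There is a bounded $2\times2$ matrix function $G_k(t)$, depending only on $u$ up to time $t$, such that every solution of (2.2) with $h(0)=0$ satisfies $\dot b=G_kb$. Moreover,*

$$
G_k(t)=SN+ik\alpha(t)-\eta k^2+O(\varepsilon^2k^2)\qquad\text{for }t\ge\gamma^{-1}\log(1/|k|).\tag{2.4}
$$

*The propagator $\Psi_k$ of $G_k$ satisfies $\|\Psi_k(t,0)\|\le\|\Phi_k(t)\|\le C\|\Psi_k(t,0)\|$.*

*Proof.* We seek operators $H(t)$ from $\mathbb C^2$ to mean-zero fields such that

$$
H(t)=\int_0^tT_k(t,r)R_k(r)\Psi_k(r,t)\,dr,\qquad G_k=SN-\eta k^2+ik\,\mathcal EH .\tag{2.5}
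$$

Since $\|e^{\tau SN}\|\le1+|\tau|$, any generator uniformly close to $SN$ has a propagator bounded by $Ce^{\gamma|t-r|/2}$ in both time directions. If two such generators differ by at most $d$, their propagators differ by at most $Cde^{\gamma|t-r|}$.

By Lemma 2.2, the right side of (2.5) therefore maps a ball $\sup_t\|H\|\le C\varepsilon$ into itself for small $k$, with Lipschitz constant $O(|k|)$. The iterates depend only on the past of $u$, and so does the fixed point. The same estimates give

$$
\|H(t)-H_*(t)\|\le C\varepsilon(|k|+e^{-\gamma t}),
$$

which proves (2.4).

For an arbitrary solution of (2.2), put $w=h-Hb$. Variation of constants and (2.5) yield

$$
\dot b=G_kb+ik\,\mathcal Ew,\qquad w(t)=T_k(t,0)h(0)-ik\int_0^tT_k(t,r)H(r)\mathcal E(r)w(r)\,dr .
$$

By Gronwall's inequality, $\|w(t)\|\le Ce^{-\gamma t}\|h(0)\|$. In particular, $w=0$ if $h(0)=0$. Such initial values are solenoidal, which gives the lower bound for $\|\Phi_k\|$.

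In general,

$$
b(t)=\Psi_k(t,0)\Big(b(0)+ik\int_0^t\Psi_k(0,r)\mathcal E(r)w(r)\,dr\Big),
$$

and the bracket is at most $C\|B(0)\|$. Since $\|\Psi_k(t,0)\|\ge ce^{-\gamma t/2}$, the upper bound follows. ∎

### 2.3 Fluctuations of the α-effect

Lemmas 2.1 and 2.2, together with $\omega(r)\le e^{\gamma(t-r)}\omega(t)$ for $r\le t$, give

$$
|\alpha(t)|\le C\varepsilon^2,\qquad|\alpha(t)-\tilde\alpha(t)|\le C\varepsilon^2\omega(t).\tag{2.6}
$$

Changing the sign of every $\xi_{n,p}$, while keeping every $\xi'_{n,p}$, replaces $u(t,x)$ by $-u(t,-x)$ and $(H_*b)(x)$ by $(H_*b)(-x)$. It therefore changes the sign of $\alpha$, so $\mathbb E\alpha(t)=0$.

Put $A_n=\int_{n-1}^n\alpha\,dt$. By (2.6), resampling the coefficients with time index at most $n$ changes $A_j$ by $O(\varepsilon^2e^{-\gamma(j-n)})$ for $j>n$. The same bound thus holds for $\mathbb E[A_j|\mathcal F_n]$. Following [2], define

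$$
\chi_n=\sum_{j>n}\mathbb E[A_j|\mathcal F_n],\qquad\mu_n=A_n+\chi_n-\chi_{n-1}=\sum_{j\ge n}\big(\mathbb E[A_j|\mathcal F_n]-\mathbb E[A_j|\mathcal F_{n-1}]\big).
$$

Both are $O(\varepsilon^2)$, and the $\mu_n$ are martingale differences. Let $d_n=(\mu_n)_{12}$ and $\sigma_n^2=\mathbb Ed_n^2$. The sequence $\sigma_n^2$ has period $1/S$, and we define $a\ge0$ by

$$
a^2=S\sum_{n=1}^{1/S}\sigma_n^2=\lim_{t\to\infty}\frac1t\,\mathbb E\Big(\int_0^t\alpha_{12}\,ds\Big)^2 .\tag{2.7}
$$

Resampling in the series for $\mu_j$ also gives

$$
\big|\mathbb E[d_j^2|\mathcal F_n]-\sigma_j^2\big|\le Ce^{-\gamma(j-n)},\qquad j>n.\tag{2.8}
$$

**Proposition 2.4.** *For fixed $\varepsilon$, we have $0<c\le a\le C$ uniformly in $S$.*

*Proof.* The upper bound is immediate. For the lower bound, we first construct one helical input along which $\alpha_{12}$ stays away from zero.

Take $\xi_{n,p}=\beta e_3$ and $\xi'_{n,p}=\beta e_1$ for all $n$ and all $p=(p_1,1,0)$. Set the other coefficients to zero. Here $0<\beta\le\frac12$ will be small, and we put $\varepsilon'=\beta\varepsilon$. By Lemma 2.1, applied with amplitude $\varepsilon'$, and by (2.1), we have up to $O(\varepsilon'^2)$

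$$
u_1=\varepsilon'\sum_p\frac{W_p(t)}{|p(t)|^2}\sin(p(t)\cdot x),\qquad u_3=\varepsilon'\sum_pW_p(t)\cos(p(t)\cdot x).
$$

The sums run over $p=(p_1,1,0)$. For the renewing flow and for (1.3), respectively,

$$
W_p(t)=g(|p(t)|),\qquad W_p(t)=\int_{-\infty}^te^{-\nu\int_s^t|p|^2}g(|p(s)|)\,ds .
$$

By (2.3), the field $h=H_*(t)e_2$ equals $\int_{-\infty}^tT_0(t,r)\partial_2u(r)\,dr$. Lemma 2.2 allows us to replace $T_0$ by the propagator for $u=0$, with an error $O(\varepsilon'^2)$ in $h$. On the first and third components, that propagator is the multiplier $e^{-\eta\int_r^t|p|^2}$. Since $-\alpha_{12}=\langle u_3h_1-u_1h_3\rangle$, we obtain

$$
-\alpha_{12}(t)=\frac{\varepsilon'^2}2\sum_p\int_{-\infty}^te^{-\eta\int_r^t|p|^2}W_p(t)W_p(r)\Big(\frac1{|p(t)|^2}+\frac1{|p(r)|^2}\Big)dr+O(\varepsilon'^3).
$$

All terms of the sum are nonnegative. If $p_1$ is an integer nearest to $S(t-1)$, then $1\le|p(s)|\le2$ on $[t-2,t]$, and hence $W_p\ge c$ on $[t-1,t]$. We can therefore fix $\beta$, independently of $S$, so that $-\alpha_{12}(t)\ge c_1>0$ for all $t$.

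Now return to the random input. Consider the event that every coefficient active during $(n,n+\ell]$ lies within a distance $r_0$ of its value above. On this event, the distance to the helical input satisfies $\omega(t)\le Cr_0+Ce^{-\gamma(t-n)}$ for $n<t\le n+\ell$. For small $r_0$, (2.6) and the boundedness of $\chi$ imply

$$
-\sum_{j=n+1}^{n+\ell}d_j\ge\frac{c_1\ell}2-C .
$$

Fix $\ell$ so that the right side is at least $1$. The event constrains boundedly many coefficients, so its probability is at least some $c_2>0$ independent of $n$ and $S$. By orthogonality of martingale differences, $\sum_{j=n+1}^{n+\ell}\sigma_j^2\ge c_2$ for every $n$. Hence $a^2\ge c_2/\ell$. ∎

### 2.4 Explicit formula for the limiting exponent

The long-wave limit of (2.4) will be the following equation in $\mathbb C^2$, driven by a real Brownian motion:

$$
dv=Nv\,dt+iN^{\mathsf T}v\,dW,\qquad\text{that is,}\qquad dv_1=iv_2\,dW,\quad dv_2=v_1\,dt .\tag{2.9}
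$$

With derivatives taken over $\mathbb R$, its generator is

$$
\mathcal LF(v)=DF(v)[Nv]+\tfrac12q_F(v),\qquad q_F(v)=D^2F(v)[iN^{\mathsf T}v,iN^{\mathsf T}v].
$$

We need its Lyapunov exponent in the following form, which is stable under perturbation.

**Proposition 2.5.** *For every $\theta>0$ there is a smooth $F:\mathbb C^2\setminus\{0\}\to\mathbb R$ such that $F(zv)=\log|z|+F(v)$ for $z\in\mathbb C\setminus\{0\}$, and $|\mathcal LF-c_*|\le\theta$.*

*Proof.* Equation (2.9) induces a diffusion with smooth coefficients on the compact space $\mathbb{CP}^1$. Let $P_t$ be its semigroup. The function $\zeta=\mathcal L\log|\cdot|$ is smooth on $\mathbb{CP}^1$. We claim that the Furstenberg–Khasminskii integral $\int\zeta\,d\pi$ equals $c_*$ for every stationary measure $\pi$.

We have $d\operatorname{Re}(v_1\bar v_2)=|v_1|^2dt$, so the set $O=\{\operatorname{Re}(v_1\bar v_2)>0\}$ is never left. It is reached from every point with positive probability. If $v_1(0)\ne0$, this follows from the support theorem with zero control. If $v_1(0)=0$, the process enters $O$ immediately. Hence $\pi(O)=1$.

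On $O$, the ratio $Z=v_1/v_2$ satisfies

$$
\operatorname{Re}Z>0,\qquad dZ=-Z^2dt+i\,dW .
$$

The drift of $|Z|^2$ is $1-2|Z|^2\operatorname{Re}Z$. Thus $\mathbb E_z\int_0^t2|Z|^2\operatorname{Re}Z\,ds\le|z|^2+t$. Truncating the integrand, averaging over $\pi$ and letting $t\to\infty$ gives $\int|Z|^2\operatorname{Re}Z\,d\pi\le\frac12$. In particular, $\operatorname{Re}Z\in L^3(\pi)$. Taking stationary expectations in

$$
\int_0^1(\operatorname{Im}Z)^2ds=\operatorname{Re}Z(1)-\operatorname{Re}Z(0)+\int_0^1(\operatorname{Re}Z)^2ds
$$

now shows that $Z\in L^2(\pi)$.

This justifies the Laplace transform calculation of [4]. The function $\Lambda(s)=\int e^{-sZ}d\pi$ is bounded and $C^2$ on $[0,\infty)$. Itô's formula gives $\Lambda''=\frac s2\Lambda$. The only bounded solution with $\Lambda(0)=1$ is $\operatorname{Ai}(2^{-1/3}s)/\operatorname{Ai}(0)$.

Since $\log|v|=\log|v_2|+\frac12\log(1+|Z|^2)$ and $d\log|v_2|=\operatorname{Re}Z\,dt$, stationarity yields

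$$
\int\zeta\,d\pi=\int\operatorname{Re}Z\,d\pi=-2^{-1/3}\frac{\operatorname{Ai}'(0)}{\operatorname{Ai}(0)}=c_* .
$$

It follows that $T^{-1}\int_0^TP_t\zeta\,dt\to c_*$ uniformly. Otherwise, a weak limit of time-averaged transition probabilities would be a stationary measure contradicting the claim. For large $T$, the smooth function

$$
F=\log|\cdot|+\int_0^T(1-t/T)P_t\zeta\,dt
$$

has the required properties, because $\mathcal LF=T^{-1}\int_0^TP_t\zeta\,dt$. ∎

## 3 Transition from decay to dynamo action

We now combine Propositions 2.3–2.5. Throughout, we use that averages of bounded martingale differences tend to zero almost surely.

*Proof of Theorem 1.1.* By complex conjugation we may assume $k>0$. Put

$$
\delta=(aSk)^{2/3},\qquad\rho=\delta/S=a^{2/3}(k^2/S)^{1/3},\qquad J=\operatorname{diag}(1/\rho,1).
$$

Then $\delta\le\rho$ and $k=\rho\sqrt\delta/a$. By Proposition 2.4, $\rho$ is uniformly small when $k^2/S$ is small.

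We have $J(SN)J^{-1}=\delta N$. For any matrix $K$,

$$
kJKJ^{-1}=\sqrt\delta\,\hat K,\qquad\text{where}\quad\hat K=a^{-1}K_{12}N^{\mathsf T}+O(\rho|K|).\tag{3.1}
$$

The map $K\mapsto\hat K$ is linear and deterministic. Since $(N^{\mathsf T})^2=0$, we have $\hat K\hat K'=O(\rho)$ for bounded $K,K'$.

Let $b$ be the mean field of a fixed nonzero seed. For large $t$, (2.4) shows that $Jb$ has the generator $\delta N+i\sqrt\delta\,\hat\alpha(t)+O(\delta\rho)$. Expanding the propagator over one unit of time gives, for all large $n$,

$$
Jb(n)=\big(I+\delta N+i\sqrt\delta\,\hat A_n+O(\delta\sqrt\rho)\big)Jb(n-1).
$$

Define the $\mathcal F_n$-measurable vectors $Y_n=(I+i\sqrt\delta\,\hat\chi_n)Jb(n)$. They have the same exponential growth rates as $b$. Using the product bound after (3.1) once more, we find

$$
Y_n=\big(I+\delta N+i\sqrt\delta\,\hat\mu_n+O(\delta\sqrt\rho)\big)Y_{n-1}.\tag{3.2}
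$$

Take $F$ from Proposition 2.5 with tolerance $\theta/2$. From now on, constants may depend on $F$. Taylor's formula and homogeneity give

$$
\begin{aligned}
F(Y_n)-F(Y_{n-1})={}&\sqrt\delta\,DF(Y_{n-1})[i\hat\mu_nY_{n-1}]+\delta\,\mathcal LF(Y_{n-1})\\
&+\frac{\delta}{2a^2}(d_n^2-a^2)\,q_F(Y_{n-1})+O(\delta\sqrt\rho).
\end{aligned}\tag{3.3}
$$

The first term is a bounded martingale difference. To average the third term, set

$$
\psi_n=\sum_{j>n}\mathbb E[d_j^2-\sigma_j^2|\mathcal F_n],\qquad\psi_n'=\sum_{j=1}^n(a^2-\sigma_j^2).
$$

By (2.8), $|\psi_n|\le C$. The sequence $\psi'_n$ is deterministic, and $|\psi'_n|\le C/S$ by periodicity. Moreover,

$$
d_n^2-a^2=m_n+(\psi+\psi')_{n-1}-(\psi+\psi')_n
$$

with bounded martingale differences $m_n$. The terms $m_nq_F(Y_{n-1})$ average to zero. After summation by parts, it remains to average

$$
(\psi_n+\psi_n')\big(q_F(Y_n)-q_F(Y_{n-1})\big).
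$$

The function $q_F$ is smooth and homogeneous of degree zero. By (3.2), its increment is a martingale difference of size $O(\sqrt\delta)$ plus a term $O(\delta)$. So $\psi_n$ contributes $O(\sqrt\delta)$ to the long-time average. Since $\psi'_n$ is deterministic, it contributes only $O(\delta/S)=O(\rho)$.

Summing (3.3), we conclude that almost surely

$$
\limsup_{n\to\infty}\Big|\frac1n\log|b(n)|-c_*\delta\Big|\le\delta\Big(\frac\theta2+C\sqrt\rho\Big).
$$

Choose $\kappa$ so that $C\sqrt\rho\le\theta/2$. Since $G_k$ is bounded, this proves the assertion about seeds. Applying it to the seeds $e_1,e_2$ and using Proposition 2.3 proves the assertion about $\lambda(k)$. ∎

**Remark 3.1.** A mean turbulent diffusivity, including a shear–current term of either sign, belongs to the remainder in (2.4). The proof shows that it does not affect the leading growth rate when $k^2\ll S$. In this range the growth comes from the fluctuations of $\alpha_{12}$, as proposed in [17, 3].

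*Proof of Theorem 1.2.* Recall that $k_0$ is independent of small $\varepsilon$. Since $\|\nabla_kB\|\ge|k|\|B\|$, the energy inequality gives

$$
\lambda(k)\le\frac S2+\frac{C\varepsilon^2}{\eta}-\frac{\eta k^2}2 .
$$

For small $\varepsilon$, this proves the first bound when $|k|\ge k_0$.

For $0<|k|\le k_0$, put $Y_n=e^{\eta k^2n}(I+ik\chi_n)b(n)$. By (2.4), for all large $n$,

$$
Y_n=\big(I+ik\mu_n+O(S+\varepsilon^2k^2)\big)Y_{n-1},
$$

uniformly for small $\varepsilon$. Since $\mu_n=O(\varepsilon^2)$ is a martingale difference,

$$
\mathbb E|Y_n|^2\le\big(1+C(S+\varepsilon^2k^2)\big)\,\mathbb E|Y_{n-1}|^2 .
$$

The Borel–Cantelli lemma and Proposition 2.3 give $\lambda(k)\le-\eta k^2+C(S+\varepsilon^2k^2)$. This completes the first bound.

Now fix $\varepsilon$ and apply Theorem 1.1 with $\theta=c_*/2$. At $k^2=\kappa S$ it gives $\lambda(k)\ge cS$. For $k^2\le\kappa S$ it gives $\lambda(k)\le CS(k^2/S)^{1/3}$. Together with the first bound, these imply the remaining assertions. ∎

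In the Kazantsev model different vertical wave numbers are coupled, and Proposition 2.3 is not available. We use instead that every transfer between modes contributes nonnegatively to the covariance.

*Proof of Theorem 1.3.* For a constant vector $n\perp p$, the pair of noise fields $n\cos(p\cdot x)$, $n\sin(p\cdot x)$ contributes $\frac12(n\cdot\nabla)^2$ to the Itô drift. The Itô form of (1.1) thus has the diffusion matrix

$$
\mathcal D(t)=\eta I+\frac{\varepsilon^2}{2L}\sum_{p\ne0}g(|p(t)|)^2\Pi_{p(t)}\le C,
$$

where $C$ is independent of $L$. Since $\eta>0$, this linear system is coercive, and its solution has locally bounded second moments.

Put $M_q=\mathbb E\,B_qB_q^*$ and $U_q(t,s)=e^{(t-s)SN}\exp(-\int_s^tq\cdot\mathcal Dq)$, where $q$ is evaluated at the integration time. The Itô isometry gives

$$
M_q(t)=U_q(t,0)M_q(0)U_q(t,0)^*+\frac{\varepsilon^2}L\int_0^t\sum_{r\ne q}g(|q(s)-r(s)|)^2\sum_nU_q(t,s)K_nM_r(s)K_n^*U_q(t,s)^*\,ds .\tag{3.4}
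$$

Here $n$ runs through a real orthonormal basis of $(q(s)-r(s))^\perp$, and $K_nv=q(s)\times(n\times v)$. Every term is a nonnegative matrix, so any of them may be discarded in a lower bound.

Let $\kappa=\kappa_0S^{2/3}$ with $\kappa_0$ small, and assume $L\ge2/\kappa$. The set $\mathcal I=L^{-1}\mathbb Z\cap[\kappa,2\kappa]$ has at least $\kappa L/2$ elements. Define

$$
y(t)=\sum_{k\in\mathcal I}\operatorname{tr}M_{ke_3}(t),\qquad
\mathcal J(s)=\{q\in\mathcal P:\ q_1-\lfloor Ss\rfloor\in\{0,1\},\ q_2=1,\ 0\le q_3\le1\}.
$$

For $q\in\mathcal J(s)$, the first component of $q(s')$ is at most $2$ in modulus when $s'\in[s-1,s]$. Hence $g(|q(s')-ke_3|)\ge c$ for $k\in\mathcal I$.

*Transfer to small scales.* Let $b\perp e_3$ and $n\perp q(s')-ke_3$. Then

$$
q(s')\times(n\times b)=(q(s')\cdot b)\,n-kn_3b .
$$

This is a linear map of $n$ into $q(s')^\perp$, with smallest singular value at least $|q(s')\cdot b|-2\kappa|b|$. For each $q_3$, that quantity is at least $c|b|$ for one of the two values of $q_1$.

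Furthermore, $U_q(s,s')$ maps $q(s')^\perp$ onto $q(s)^\perp$ with bounded inverse, and there are at least $L$ values of $q_3$. By (3.4), for $s\ge1$ there are numbers $m_q(s)\ge0$ such that

$$
M_q(s)\ge m_q(s)\Pi_{q(s)},\qquad\sum_{q\in\mathcal J(s)}m_q(s)\ge c\int_{s-1}^sy(s')\,ds' .\tag{3.5}
$$

*Transfer back to large scales.* For $\tau=t-s$,

$$
e_2\cdot e^{\tau SN}\big(ke_3\times(n\times v)\big)=k\,w\cdot(n\times v),\qquad w=e_1-S\tau e_2 .
$$

Let $q\in\mathcal J(s)$. Sum $|w\cdot(n\times v)|^2$ over orthonormal bases of $(q(s)-ke_3)^\perp$ for $n$ and of $q(s)^\perp$ for $v$. The result is

$$
2\,\frac{(w\cdot q(s))^2}{|q(s)|^2}+O(k|w|^2)\ge c(S\tau)^2\qquad\text{if }S\tau\ge4 .
$$

Put $T=\kappa^{-2}$, so that $ST\ge4$ for small $\kappa_0$. For $T\le\tau\le2T$, the damping factor of the mode $ke_3$ is bounded below. We keep only these times and the modes in $\mathcal J(s)$ in (3.4), and sum over $k\in\mathcal I$. With (3.5), this gives for $t\ge3T$

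$$
y(t)\ge c\,\kappa^3(ST)^2\,T\inf_{[t-3T,\,t-T]}y=c\,\kappa_0^{-3}\inf_{[t-3T,\,t-T]}y .
$$

The constant $c$ does not depend on small $\kappa_0$. Fix $\kappa_0$ so that the prefactor is at least $2$.

For a seed $e_2\cos kx_3$ with $k\in\mathcal I$, the first term of (3.4) shows that $y_0=\inf_{[0,3T]}y>0$. Induction over intervals of length $T$ gives $y(t)\ge y_02^{t/(3T)-1}$. The theorem follows, since $\mathbb E\|B\|^2\ge y$ and $1/T=\kappa_0^2S^{4/3}$. ∎

## 4 Summary and outlook

An arbitrarily weak linear shear turns the mirror-symmetric flows considered here into almost sure dynamos. Long waves grow at the asymptotic rate $c_*(aS|k|)^{2/3}$. For weak flows, the fastest modes have growth rate of order $S$ and wave number of order $\sqrt S$, as observed in [18].

The almost sure results require a flow that is periodic in, or independent of, the vertical coordinate. For flows that decorrelate along the height of the box, we have proved growth of the mean energy only, and the sign of the almost sure exponent remains open. We have not treated three-dimensional periodic flows at large magnetic Reynolds number, where Lemma 2.2 can fail, nor saturation by the Lorentz force.

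## References

[1] M. Coti Zelati, M. Sorella and D. Villringer. Alpha-unstable flows and the fast dynamo problem. arXiv:2504.00855, 2025.

[2] M. I. Gordin. The central limit theorem for stationary processes. *Soviet Math. Dokl.*, 10:1174–1176, 1969.

[3] T. Heinemann, J. C. McWilliams and A. A. Schekochihin. Large-scale magnetic field generation by randomly forced shearing waves. *Phys. Rev. Lett.*, 107:255004, 2011.

[4] P. Horvai. Lyapunov exponent for inertial particles in the 2D Kraichnan model as a problem of Anderson localization with complex valued potential. arXiv:nlin/0511023, 2005.

[5] A. P. Kazantsev. Enhancement of a magnetic field by a conducting fluid. *Sov. Phys. JETP*, 26:1031, 1968.

[6] N. Kleeorin and I. Rogachevskii. Mean-field dynamo in a turbulence with shear and kinetic helicity fluctuations. *Phys. Rev. E*, 77:036307, 2008.

[7] H. J. Kushner. *Approximation and Weak Convergence Methods for Random Processes.* MIT Press, 1984.

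[8] J. C. McWilliams. The elemental shear dynamo. *J. Fluid Mech.*, 699:414, 2012.

[9] D. Mitra and A. Brandenburg. Scaling and intermittency in incoherent α-shear dynamo. *Mon. Not. R. Astron. Soc.*, 420, 2012. arXiv:1107.2419.

[10] M. A. Pinsky and V. Wihstutz. Lyapunov exponents of nilpotent Itô systems. *Stochastics*, 25:43–57, 1988.

[11] M. R. E. Proctor. Effects of fluctuation on αΩ dynamo models. *Mon. Not. R. Astron. Soc.*, 382:L39, 2007.

[12] F. Rincon. Dynamo theories. *J. Plasma Phys.*, 85, 2019. arXiv:1903.07829.

[13] G. O. Roberts. Spatially periodic dynamos. *Phil. Trans. R. Soc. A*, 266:535–558, 1970.

[14] I. Rogachevskii and N. Kleeorin. Electromotive force and large-scale magnetic dynamo in a turbulent flow with a mean shear. *Phys. Rev. E*, 68:036301, 2003.

[15] K. Rowan. An AI-discovered smooth random fast dynamo on $\mathbb T^3$. arXiv:2608.20105, 2026.

[16] C. Sadel and H. Schulz-Baldes. Positive Lyapunov exponents and localization bounds for strongly mixing potentials. *Adv. Theor. Math. Phys.*, 12, 2008.

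[17] E. T. Vishniac and A. Brandenburg. An incoherent α–Ω dynamo in accretion disks. *Astrophys. J.*, 475:263, 1997.

[18] T. A. Yousef, T. Heinemann, A. A. Schekochihin, N. Kleeorin, I. Rogachevskii, A. B. Iskakov, S. C. Cowley and J. C. McWilliams. Generation of magnetic field by combined action of turbulence and shear. *Phys. Rev. Lett.*, 100:184501, 2008.

[19] Ya. B. Zeldovich. The magnetic field in the two-dimensional motion of a conducting turbulent liquid. *Sov. Phys. JETP*, 4:460–462, 1957.
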